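# Chang's Conjecture at all successor cardinals: a short proof from a supercompact cardinal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Eskew and Hayut proved, from a huge cardinal, that $(\lambda^+,\lambda)\twoheadrightarrow(\mu^+,\mu)$ can hold for every successor cardinal $\lambda$ and every infinite $\mu<\lambda$. We give a short proof that needs only a supercompact cardinal.

## 1. Introduction

For infinite cardinals $\mu<\lambda$, the relation $(\lambda^+,\lambda)\twoheadrightarrow(\mu^+,\mu)$ says that every structure on $\lambda^+$ in a countable language has an elementary substructure $Z$ with $|Z|=\mu^+$ and $|Z\cap\lambda|=\mu$.

**Previous results.** From a huge cardinal, Kunen's method [10] gives $(\mu^{++},\mu^+)\twoheadrightarrow(\mu^+,\mu)$ for one given regular $\mu$. Answering a question of Foreman [7, Question 7], Eskew and Hayut [3] used a huge cardinal to obtain the relation simultaneously for all successor $\lambda$ and all infinite $\mu<\lambda$. Their model satisfies GCH (see also [4, §1]). They also obtained some instances with $\lambda>\mu^+$ from less than a supercompact cardinal.

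The later simplifications [2, 5] concern single instances and use huge or 2-huge cardinals. I know of no other proof of the global theorem. Nor do I know of an earlier consistency proof of $(\aleph_3,\aleph_2)\twoheadrightarrow(\aleph_2,\aleph_1)$ from a supercompact cardinal.

**Theorem.** *If ZFC is consistent with a supercompact cardinal, then ZFC + GCH is consistent with the statement that $(\lambda^+,\lambda)\twoheadrightarrow(\mu^+,\mu)$ for every regular $\lambda$ and every infinite cardinal $\mu<\lambda$.*

Singular $\mu$ are included. In our model every uncountable regular cardinal is a successor. If $\kappa$ is huge with target $\delta$, then $V_\delta$ is a model of ZFC in which $\kappa$ is supercompact, so the Theorem implies that of Eskew and Hayut.

**What is new.** The hypothesis is weaker and the proof is simpler. The proof in [3] needs:

- absorption lemmas for Easton collapses;
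- liftings of huge and almost huge embeddings;
- reflection for Magidor–Malitz quantifiers, with an Erdős–Rado argument;
- a Radin forcing with interleaved collapses and guiding generics, whose Prikry property has to be proved.

We use none of these. The new idea is to force with the reduced product of all potential counterexamples (Proposition 1). This gives a form of Chang's Conjecture that survives any small forcing preserving the target cardinal, followed by a Levy collapse (Lemma 2). We can therefore add an ordinary Radin club first and collapse afterwards. Beyond basic forcing theory, we quote only Laver's indestructibility theorem and the textbook properties of Radin forcing.

**Borrowed ideas.** Using a Radin club to handle singular $\mu$ follows [3]. So does the device of choosing a counterexample for each $\alpha<\kappa$ and evaluating the image of this sequence at $\kappa$. Lemma 2 uses Laver's term ordering. Lemma 3 is due to Foreman [6], and we include its proof.

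## 2. Conventions and quoted results

Posets are nonempty preorders, and $q\le p$ means that $q$ is stronger. A poset is *$\delta$-closed* if decreasing sequences of length less than $\delta$ have lower bounds. It is *$\delta$-directed-closed* if directed sets of size less than $\delta$ have lower bounds. The poset $\mathrm{Col}(\delta,\beta)$ consists of the partial functions from $\delta$ to $\beta$ of size less than $\delta$. We identify names that are forced to be equal.

For infinite ordinals $\alpha,\beta$ with $|\alpha|<|\beta|$, let $\mathrm{CC}(\beta,\alpha)$ be the statement:

> For every $f:[\beta^+]^{<\omega}\to\beta$ there is $X\subseteq\beta^+$ of size $\alpha^+$ such that $f$ takes at most $|\alpha|$ values on $[X]^{<\omega}$.

This depends only on $|\alpha|$ and $|\beta|$.

If $\lambda^\mu=\lambda$, then $\mathrm{CC}(\lambda,\mu)$ implies $(\lambda^+,\lambda)\twoheadrightarrow(\mu^+,\mu)$. Indeed, given a Skolemized structure on $\lambda^+$, put $f(a)=\mathrm{Hull}(a\cup\mu)\cap\lambda$. There are at most $\lambda$ possible values, each a set of size $\mu$. For the resulting $X$, the substructure $\mathrm{Hull}(X\cup\mu)$ is as required.

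**Fact L** (Laver [11]). *If $\kappa$ is supercompact, there is a generic extension in which $\kappa$ is supercompact and remains so after any $\kappa$-directed-closed forcing.*

**Fact R** (Radin [12], Mitchell; see [8, §5.1] or the review in [1, §1.1]). *Let $j:W\to M$ witness that $\kappa$ is $2^\kappa$-supercompact in $W$. Let $A\subseteq\kappa$ be a set of inaccessible cardinals with $\kappa\in j(A)$. Then $W$ has a cardinal-preserving generic extension $N$ in which $\kappa$ is regular and some $C\subseteq A$ is club in $\kappa$. Moreover, for each successor point $\beta$ of $C$, some extension $N_\beta\subseteq N$ of $W$ by a poset of size less than $\beta$ has the same subsets of $\beta^+$ as $N$.*

The forcing here is ordinary Radin forcing, without collapses. It uses the measure sequence of length $\kappa^+$ derived from $j$, below the condition that restricts all points to $A$.

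The last clause is the usual factorization. Below a condition that mentions $\beta$ and its predecessor $\gamma$ in $C$, the forcing is a product. The lower factor has size at most $2^\gamma<\beta$. The upper factor has the Prikry property, and its direct extension order is $\beta^{++}$-closed because its measures live on measurable cardinals above $\beta$. So the upper factor adds no subsets of $\beta^+$, and hence no new nice names for such subsets in the lower factor.

## 3. An intersection property

**Definition.** For infinite cardinals $\alpha<\lambda$, let $\Phi(\lambda,\alpha)$ be the statement:

> Suppose $Q$ is an $\alpha^+$-directed-closed poset of size at most $\lambda$, and $D_a\subseteq Q$ is dense open for each $a\in[\lambda^+]^{<\omega}$. Then there is $X\subseteq\lambda^+$ of size $\alpha^+$ with $\bigcap\{D_a:a\in[X]^{<\omega}\}\ne\emptyset$.

**Proposition 1.** *If $\kappa$ is supercompact, then in some generic extension $W$ there are $j$ and $A$ as in the hypothesis of Fact R such that $\Phi(\beta,\alpha)$ holds for all $\alpha<\beta$ in $A$.*

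*Proof.* By Fact L, assume that $\kappa$ is indestructible in $V$. Let $\lambda=2^\kappa$, so that $\lambda^\kappa=\lambda$.

Let $B$ be the set of infinite cardinals $\alpha<\kappa$ for which $\Phi(\lambda,\alpha)$ fails. For each $\alpha\in B$ choose a counterexample $Q_\alpha$, $\langle D^\alpha_a:a\in[\lambda^+]^{<\omega}\rangle$. For all other $\alpha<\kappa$, let $Q_\alpha=D^\alpha_a$ be a single point. Order $R=\prod_{\alpha<\kappa}Q_\alpha$ by
$$r\le s\iff r(\alpha)\le s(\alpha)\text{ for all sufficiently large }\alpha<\kappa .$$

The poset $R$ is $\kappa$-directed-closed. To see this, let $F\subseteq R$ be directed with $|F|<\kappa$. Since $\kappa$ is regular, for all sufficiently large $\alpha$ the set $\{r(\alpha):r\in F\}$ is directed and has size at most $|\alpha|$. It therefore has a lower bound in $Q_\alpha$, and these bounds give a lower bound for $F$.

Thus $S=R\times\mathrm{Col}(\kappa,\lambda)$ is $\kappa$-directed-closed and has size $\lambda$. Let $W=V[G\times g]$ be an extension by $S$. In $W$ we have $|\lambda|=\kappa$ and $\kappa^+=(\lambda^+)^V$, and $\kappa$ is supercompact. Fix $j:W\to M$ witnessing that $\kappa$ is $2^\kappa$-supercompact in $W$.

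**Claim 1.** $\kappa\notin j(B)$.

The forcing $S$ adds no sequences of length less than $\kappa$. So for each $\alpha\in B$, our chosen counterexample is, in $W$, a counterexample to $\Phi(\kappa,\alpha)$.

Suppose $\kappa\in j(B)$. Apply $j$ to the sequence of counterexamples, and let $Q^*$, $\langle D^*_b:b\in[j(\kappa^+)]^{<\omega}\rangle$ be the term with index $\kappa$. In $M$ this is a counterexample to $\Phi(j(\kappa),\kappa)$. In particular, $Q^*$ is $\kappa^+$-directed-closed in $M$.

If $r\le s$ in $R$, then $j(r)(\kappa)\le j(s)(\kappa)$. Hence
$$\{j(r)(\kappa):r\in G\}$$
is a directed subset of $Q^*$. Since $|G|\le\kappa$ in $W$, this set belongs to $M$ and has size at most $\kappa$ there. Let $q$ be a lower bound for it.

For each $a\in[\kappa^+]^{<\omega}$, the set $(\prod_{\alpha<\kappa}D^\alpha_a)^V$ is dense in $R$, so it contains some $r\in G$. Then $q\le j(r)(\kappa)\in D^*_{j(a)}$, and so $q\in D^*_{j(a)}$.

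Now $X=j[\kappa^+]$ belongs to $M$ and has size $\kappa^+$ there. Its finite subsets are exactly the sets $j(a)$. So $q\in D^*_b$ for all $b\in[X]^{<\omega}$, a contradiction.

**Claim 2.** If $\alpha<\kappa$ is an infinite cardinal not in $B$, then $\Phi(\kappa,\alpha)$ holds in $W$.

Suppose that $s_0\in S$ forces $\dot Q$, $\langle\dot D_a:a\in[\lambda^+]^{<\omega}\rangle$ to be a counterexample, with the underlying set of $\dot Q$ contained in $\kappa$. In $V$, consider the pairs $(s,\check\xi)\in S*\dot Q$ with $s\le s_0$ and $\xi<\kappa$. They form a poset of size at most $\lambda$. It is $\alpha^+$-directed-closed, being dense in a two-step iteration of such posets.

The sets $\{(s,\check\xi):s\Vdash\check\xi\in\dot D_a\}$ are dense open in this poset. By $\Phi(\lambda,\alpha)$ in $V$, there are a set $X$ of size $\alpha^+$ and a pair $(s,\check\xi)$ such that $s\Vdash\check\xi\in\dot D_a$ for all $a\in[X]^{<\omega}$. This contradicts the choice of $s_0$ and proves the claim.

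Finally, work in $W$. Let $A$ be the set of inaccessible $\beta\in\kappa\setminus B$ such that $\Phi(\beta,\alpha)$ holds for every infinite cardinal $\alpha\in\beta\setminus B$. Then $\Phi(\beta,\alpha)$ holds for all $\alpha<\beta$ in $A$. Since $M$ is closed under $\kappa^+$-sequences, the conclusion of Claim 2 also holds in $M$. Together with Claim 1 and $j(B)\cap\kappa=B$, this gives $\kappa\in j(A)$. ∎

## 4. Two forcing lemmas

**Lemma 2.** *Suppose that $\beta$ is inaccessible and $\Phi(\beta,\alpha)$ holds in $W$. Let $W'$ be an extension of $W$ by a poset of size less than $\beta$ in which $(\alpha^+)^W$ is still a cardinal. Let $\delta$ be regular in $W'$, with $\alpha<\delta<\beta$. Then $\mathrm{Col}(\delta,\beta)^{W'}$ forces $\mathrm{CC}(\beta,\alpha)$ over $W'$.*

*Proof.* Work in $W$, and let $P$ be the small poset. By restricting to a condition, assume that $P$ forces the hypotheses on $\alpha^+$ and $\delta$. Let $\dot Q$ name $\mathrm{Col}(\delta,\beta)$. Then $P*\dot Q$ preserves $\alpha^+$ and $\beta^+$. Fix a condition $(p,\dot q)$ and a name $\dot f$ for a function $[\beta^+]^{<\omega}\to\beta$.

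Since $\beta^{|P|}=\beta$, there are only $\beta$ many $P$-names for ordinals below $\beta$. Since $P$ forces $|\dot Q|=\beta$, the same holds for names for elements of $\dot Q$. Let $T$ consist of the pairs $(\tau,Y)$ such that

- $\tau$ is a $P$-name for an element of $\dot Q$ extending $\dot q$;
- $Y$ is a set of at most $\alpha$ many $P$-names for ordinals below $\beta$.

Put $(\tau',Y')\le(\tau,Y)$ if $\Vdash_P\tau'\supseteq\tau$ and $Y'\supseteq Y$. Then $|T|\le\beta$. Also $T$ is $\alpha^+$-directed-closed: take unions in both coordinates, using that $\delta>\alpha$ is forced to be regular.

For $a\in[\beta^+]^{<\omega}$ let
$$D_a=\{(\tau,Y)\in T:\ (1,\tau)\Vdash\dot f(a)=\sigma\text{ for some }\sigma\in Y\}.$$
This set is open. To see that it is dense, let $(\tau,Y)\in T$. The poset $P$ forces that some extension of $\tau$ decides $\dot f(a)$. By the maximum principle there are $P$-names $\tau'$ and $\sigma$ for such an extension and for the value it decides. Then $(\tau',Y\cup\{\sigma\})$ extends $(\tau,Y)$ and lies in $D_a$.

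By $\Phi(\beta,\alpha)$, there are $X\subseteq\beta^+$ of size $\alpha^+$ and a pair $(\tau,Y)$ lying in $D_a$ for all $a\in[X]^{<\omega}$. The condition $(p,\tau)\le(p,\dot q)$ forces that every value of $\dot f$ on $[X]^{<\omega}$ is the interpretation of a name in $Y$. There are at most $|\alpha|$ such values. ∎

**Lemma 3** (Foreman). *Every $\beta^+$-closed forcing preserves $\mathrm{CC}(\beta,\alpha)$.*

*Proof.* Let $\dot f$ name a function $[\beta^+]^{<\omega}\to\beta$. Below any given condition, choose a decreasing sequence $\langle q_\xi:\xi<\beta^+\rangle$ such that $q_\xi$ decides $\dot f\restriction[\xi]^{<\omega}$. These decisions define a function $f^*$ in the ground model. Let $X$ witness $\mathrm{CC}(\beta,\alpha)$ for $f^*$. Since $|X|=\alpha^+<\beta^+$, we have $X\subseteq\xi$ for some $\xi<\beta^+$. Then $q_\xi$ forces that $X$ is a witness for $\dot f$. ∎

## 5. Proof of the Theorem

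Take $W$, $j$ and $A$ from Proposition 1, and then $N$ and $C$ from Fact R. For $\gamma\in C$, we write $\gamma^+$ for the successor of $\gamma$ in $W$, equivalently in $N$.

Let $\theta\le\kappa$ be the least limit point of $C$ that is regular in $N$, and replace $C$ by $C\cap\theta$. In $N$, the limit points of $C$ below $\theta$ are singular. The successor points of $C$ are inaccessible, by the last clause of Fact R.

### The forcing

In $N$, define a full-support iteration $\langle P_\gamma:\gamma\in C\cup\{\theta\}\rangle$ as follows.

- Start with $P_{\min C}=\mathrm{Col}(\omega,\min C)$.
- If $\gamma<\beta$ are consecutive in $C$, let $P_\beta=P_\gamma*\dot{\mathrm{Col}}(\dot\delta_\gamma,\beta)$, where $\dot\delta_\gamma$ is a $P_\gamma$-name for the least cardinal above $\gamma$.
- Take inverse limits at all limit points, including $\theta$.

By induction, $|P_\gamma|\le2^\gamma$ for every $\gamma\in C$, and $|P_\beta|\le\beta$ for every nonlimit point $\beta$ of $C$.

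Let $H\subseteq P_\theta$ be generic over $N$, with initial segments $H_\gamma$. By the factor lemma [9, Chapter 21], $N[H]$ is an extension of $N[H_\gamma]$ by a full-support iteration of $\delta_\gamma$-closed posets. Such an iteration is $\delta_\gamma$-closed. In particular,
$$N[H]\text{ and }N[H_\gamma]\text{ have the same }\gamma\text{-sequences of ordinals.}\tag{$*$}$$

We show that $(V_\theta)^{N[H]}$ is the required model.

### Cardinals and GCH

First, $\theta$ and all $\gamma^+$ for $\gamma\in C$ remain regular in $N[H]$. Suppose that one of them, $\rho$, does not. Then there is a nonlimit point $\beta$ of $C$ with
$$\mathrm{cf}^{N[H]}(\rho)\le\beta<\rho .$$
This is clear unless $\rho=\gamma^+$ for a limit point $\gamma$. In that case $\gamma$ is singular, so the new cofinality is strictly below $\gamma$, and again such a $\beta$ exists. By $(*)$, $\rho$ is singular in $N[H_\beta]$. This is impossible, since $|P_\beta|\le\beta<\rho$.

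It follows that $\delta_\gamma=\gamma^+$ for all $\gamma\in C$.

Now let $\mu<\theta$ be an infinite cardinal of $N[H]$, and let $\alpha=\min(C\setminus\mu)$. There are three cases.

1. If $\alpha=\min C$, then $\mu=|\alpha|=\omega$.
2. If $\alpha$ has a predecessor $\gamma$ in $C$, then $\mu=|\alpha|=\gamma^+$.
3. If $\alpha$ is a limit point of $C$, then $\mu=\alpha$ is singular.

In every case $\mu=|\alpha|$, and the successor of $\mu$ in $N[H]$ is $\alpha^+$.

By $(*)$, all subsets of $\alpha$ lie in $N[H_\alpha]$, where the next point $\alpha'$ of $C$ is still inaccessible. Hence $2^\mu\le|\alpha'|=\alpha^+$ in $N[H]$. So GCH holds below $\theta$, and $\theta$ is inaccessible in $N[H]$. Thus $(V_\theta)^{N[H]}$ satisfies ZFC + GCH.

### Chang's Conjecture

Let $\mu<\lambda<\theta$ be infinite cardinals of $N[H]$, with $\lambda$ regular. By the three cases above, $\mu=|\alpha|$ and $\lambda=|\beta|$ for some $\alpha<\beta$ in $C$, where $\beta$ has a predecessor $\gamma\ge\alpha$ in $C$. Since $\lambda^\mu=\lambda$, it suffices to prove $\mathrm{CC}(\beta,\alpha)$ in $N[H]$.

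Write $H_\beta=H_\gamma*h$, and take $N_\beta$ from Fact R. Since $|P_\gamma|<\beta$, we may regard $P_\gamma$ as an ordering of an ordinal below $\beta$. It then belongs to $N_\beta$.

The models $N_\beta$ and $N$ have the same subsets of $\beta^+$, and hence the same nice $P_\gamma$-names for such subsets. So $N_\beta[H_\gamma]$ and $N[H_\gamma]$ have the same subsets of $\beta^+$. In particular they have the same poset $\mathrm{Col}(\gamma^+,\beta)$, which has size $\beta$. Comparing nice names once more, we see that
$$N_\beta[H_\gamma][h]\text{ and }N[H_\beta]\text{ have the same subsets of }\beta^+.\tag{$**$}$$

Now $N_\beta[H_\gamma]$ is an extension of $W$ by a poset of size less than $\beta$, and $\alpha^+$ and $\gamma^+$ are regular in it. Also $\Phi(\beta,\alpha)$ holds in $W$, because $\alpha,\beta\in A$. Lemma 2, with $\delta=\gamma^+$, gives $\mathrm{CC}(\beta,\alpha)$ in $N_\beta[H_\gamma][h]$. By $(**)$, it holds in $N[H_\beta]$. The rest of the iteration is $\beta^+$-closed, so by Lemma 3 it holds in $N[H]$. ∎

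**Remark.** A single instance with $\mu$ regular needs no Radin forcing. For example, take $\alpha<\beta$ in $A$. Over $W$, the poset $\mathrm{Col}(\omega_1,\alpha)*\dot{\mathrm{Col}}(\alpha^+,\beta)$ forces $|\alpha|=\aleph_1$ and $|\beta|=\aleph_2=2^{\aleph_1}$. By Lemma 2 it forces $(\aleph_3,\aleph_2)\twoheadrightarrow(\aleph_2,\aleph_1)$.
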